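\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{crl}{Corollary}
\newtheorem{cnj}{Conjecture}
\newtheorem{lmm}{Lemma}
\newtheorem{rmk}{Remark}
\newtheorem{dfn}{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tr}{Tr}

\title{$p$-adic CM-periods and the zeros of $p$-adic Artin $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The absolute Frobenius action on CM motives attaches a $p$-adic height to each totally odd Artin representation without a trivial zero.
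The $p$-adic analogue of Colmez's conjecture predicts that this height is the logarithmic derivative at $s=0$ of a $p$-adic Artin $L$-function.
For odd $p$, we prove this prediction up to a bounded analytic function, with no restriction on the Galois group:
the heights of the cyclotomic twists of a representation are the values of one meromorphic function,
which has the same principal parts as $L_p'/L_p$ away from the trivial zeros and the pole of $L_p$.
In particular, $p$-adic CM-periods determine the nontrivial zeros of $p$-adic Artin $L$-functions with their multiplicities.
The key is a trace formula which relates the heights to the Iwasawa module of ideal classes.
Applied to Fermat curves, it turns the reciprocity law of Coleman and Kashio into a new proof of the Iwasawa main conjecture for $\Q(\mu_{p^\infty})$.
\end{abstract}

\section{Introduction}

We begin with Colmez's conjecture \cite{Cz}.
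Colmez showed that the heights of CM abelian varieties, which are normalized logarithms of their periods,
come from a linear functional on Artin characters.
He conjectured that its value at a totally odd character is the logarithmic derivative of an Artin $L$-function at $s=0$.
The abelian case \cite{Cz,Ob} rests on the periods of Fermat curves. An averaged form is proved in \cite{AGHM,YZ}.

This paper concerns the $p$-adic analogue.
Let $p$ be an odd prime. We fix $\Qb\subset\mathbb C$ and $\Qb\subset\Qp$, which give a complex conjugation $c$ and a decomposition group $D_p$ in $G_\Q$.
Let $\kappa=\omega\langle\kappa\rangle$ be the $p$-adic cyclotomic character, where $\omega$ is the Teichm\"uller character.
Let $\rho$ be an irreducible Artin representation of $G_\Q$ over $\Qp$ which is totally odd, that is, $\rho(c)=-1$.
When $\rho^{D_p}=0$, we can replace the complex periods in Colmez's construction by the matrix of the absolute Frobenius on algebraic de Rham cohomology.
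This gives a number $\hgt(\rho)\in\Qp$ (\S\ref{sheight}).

\begin{cnj}[The $p$-adic analogue of Colmez's conjecture]\label{conj}
If $\rho$ is totally odd and $\rho^{D_p}=0$, then
\[
\hgt(\rho)=\frac{L_p'(0,\rho^\vee\omega)}{L_p(0,\rho^\vee\omega)}.
\]
\end{cnj}

The condition $\rho^{D_p}=0$ says that the denominator is not zero.
The opposite case is the subject of the Gross--Stark conjecture, proved in \cite{DKV}.
For a quadratic character, Conjecture \ref{conj} is a form of Ogus' $p$-adic Chowla--Selberg formula \cite{Og}.
For Dirichlet characters the tool is Coleman's computation of the Frobenius matrices of Fermat curves \cite{Co},
which Kashio \cite{Ka1} recast as a reciprocity law on a period ring-valued beta function.
Kashio and Yoshida \cite{KY}, \cite{Ka2} conjectured generalizations of Coleman's formula to totally real base fields, in terms of $p$-adic multiple gamma functions.
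The common difficulty is that nothing is known to play the role of the Fermat curves when $\rho$ is not abelian.

Our result applies to every $\rho$.
Let $\Q_\infty$ be the cyclotomic $\Z_p$-extension of $\Q$, and put
\[
\Gamma:=\Gal(\Q_\infty/\Q),\qquad \Lambda:=\Z_p[[\Gamma]]\otimes_{\Z_p}\Qp .
\]
The elements of $\Lambda$ are bounded analytic functions on the open disc of continuous characters $\phi\colon\Gamma\to\Qp^\times$.
We call $\phi$ \emph{exceptional} for $\rho$ if $(\rho\phi)^{D_p}\neq0$ or $\rho\phi\cong\kappa$.
These points account for the trivial zeros and the pole of the $p$-adic $L$-function.
They are finite in number, and there are none if $\rho$ is not a twist of $\omega$ and has no invariants under $\ker(D_p\to\Gamma)$.
We prove (Theorem \ref{main}) that there is an element $E_\rho$ of the fraction field of $\Lambda$, \emph{with no pole at any non-exceptional point}, such that
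\begin{equation}\label{intro}
\hgt(\rho\psi)=\frac{L_p'(0,(\rho\psi)^\vee\omega)}{L_p(0,(\rho\psi)^\vee\omega)}+E_\rho(\psi)
\end{equation}
for all non-exceptional $\psi$ of finite order. If there is no exceptional point, then $E_\rho\in\Lambda$.

The numbers $\hgt(\rho\psi)$ come from abelian varieties of unbounded dimension.
Formula (\ref{intro}) says that they nevertheless lie on one meromorphic function.
Away from the exceptional points, the poles of this function are the zeros of $L_p$, and its residues give their multiplicities.
Conjecture \ref{conj} asserts in addition that $E_\rho=0$. We do not prove this in general.

The paper is organized as follows.
In \S\ref{scm} we collect the facts on CM motives that we use, and in \S\ref{sheight} we define the heights.
In \S\ref{strace} we prove a trace formula (Theorem \ref{trace}):
the height of a CM motive is congruent to the trace of $\alpha(1-\gamma)^{-1}$ on an Iwasawa module, where $\alpha$ comes from the reflex norm.
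The main results are in \S\ref{smain}.
There we interpolate the heights without any reference to $L$-functions (Theorem \ref{interp}), and then obtain (\ref{intro}) from Wiles' theorem \cite{Wi}.
In \S\ref{sfermat} we argue in the other direction.
We compute the heights for $\Q(\mu_{p^\infty})$ by \cite[Theorem 1]{Ka1}, and we deduce the main conjecture for this field from Theorem \ref{interp}.

\begin{rmk}
It was shown in \cite{Ka1} that the Frobenius action on Fermat curves refines the reciprocity law on cyclotomic units.
By Corollary \ref{mw}, it also contains the theorem of Mazur and Wiles \cite{MW} for $\Q(\mu_{p^\infty})$.
This proof uses neither congruences of modular forms \cite{MW,Wi} nor Euler systems \cite{Ru}.
\end{rmk}

\begin{rmk}
The passage from heights to class functions is Colmez's idea.
The use of the crystalline Weil group for CM-periods goes back to \cite{Og,Co}, and Breuil--Kisin lattices in CM motives appear in \cite{AGHM}.
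Up to normalization, the divisors in \S\ref{strace} are Jaulent's logarithmic divisors \cite{Ja}.
We use the transfer as in Artin's treatment of the principal ideal theorem.
A relation between $p$-adic height pairings and the operator $\gamma-1$ is familiar from Schneider's work \cite{Sch}.
\end{rmk}

\section{CM motives}\label{scm}

Let $K\subset\Qb$ be a CM-field which is Galois over $\Q$, and put $G:=\Gal(K/\Q)$.
For $x=\sum x(\tau)\tau$ in a group ring, we put $x^*:=\sum x(\tau)\tau^{-1}$.
The ring $\Z[G]$ acts on the left on $K^\times$ and on the fractional ideals of $K$. We write $k^x$ and $x\mathfrak a$ for these actions.

By a \emph{$K$-motive} we mean a CM motive over $\Qb$, for absolute Hodge cycles, which has coefficients in $K$ and rank one over $K$ \cite{DMOS}.
Its de Rham realization is a sum of lines $M_\dR=\bigoplus_{\tau\in G}M_\tau$, where $K$ acts on $M_\tau$ through $\tau$.
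Its adelic \'etale realization $M_f$ is free of rank one over the finite adeles of $K$.
The \emph{type} of $M$ is the element $\lambda\in\Z[G]$ for which $\lambda(\tau)$ is the jump of the Hodge filtration on $M_\tau$.
We use the following standard facts.

\begin{itemize}
\item[(M1)] The type identifies the group of isomorphism classes of $K$-motives, under $\otimes_K$, with
\[
S_K:=\{\lambda\in\Z[G]\mid \lambda(\tau)+\lambda(c\tau)\text{ is independent of }\tau\}.
\]
This rests on Deligne's theorem on Hodge cycles \cite{DMOS}.
The group $S_K$ is generated by CM-types. So we may write
\begin{equation}\label{tensor}
M=\textstyle\bigotimes_i H^1(A_i)^{\otimes n_i}\qquad(n_i\in\Z)
\end{equation}
with abelian varieties $A_i$ having CM by $\mathcal O_K$.
The conjugate $\sigma M$ by $\sigma\in G_\Q$ has type $\sigma\lambda$. Composing the $K$-action with $g\in G$ changes the type to $\lambda g$.

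\item[(M2)] Let $q$ be any prime and fix $\Qb\hookrightarrow\Qb_q$.
The Weil group $W_q$ of $\Q_q$ acts semilinearly on $H^1_\dR(A_i)\otimes\Qb_q$ by $\Phi_w=\Phi_{\mathrm{cris}}^{\deg w}\otimes w$ (\cite{BO}, \cite[\S5]{Ka1}).
Hence it acts on $M_\dR\otimes\Qb_q$.
Hodge cycles on abelian varieties are compatible with the $q$-adic comparison isomorphism \cite{Bl}.
Therefore every morphism of CM motives commutes with $\Phi_w$.
\end{itemize}

A \emph{lattice} of $M$ is a compact open $\mathcal O_K$-submodule $T\subset M_f$.
Let $\mathcal A$ be the group of pairs $\xi=(\sigma,f)$, where $\sigma\in G_K$ and $f\colon\sigma M\to M$ is an isomorphism.
It is an extension of $G_K$ by $K^\times$.
The element $\xi$ acts by $f\circ\sigma$ on the realizations of $M$, semilinearly on $M_\dR$ and linearly on $M_f$.
The equation $\xi T=\mathfrak a(\xi)T$ defines a homomorphism $\mathfrak a$ from $\mathcal A$ to the fractional ideals of $K$.
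The theory of Shimura and Taniyama \cite{Sh,ST}, applied to each $A_i$, gives the following.

\begin{itemize}
\item[(M3)] If $\sigma$ acts on the Hilbert class field as the (arithmetic) Artin symbol of $\mathfrak s$, then $\mathfrak a(\xi)$ lies in the ideal class of $\lambda^*\mathfrak s$.

\item[(M4)] In the situation of (M2), let $\mathfrak q$ be the induced prime of $K$ and let $N\subset W_q$ be the Weil group of $K_{\mathfrak q}$.
There is a homomorphism $N\to\mathcal A$, $w\mapsto\xi_w$, such that $\xi_w$ lies over $w$ and acts on $M_\dR\otimes\Qb_q$ as $\Phi_w$.
If $w$ induces the $k$th power of the Frobenius of $\mathfrak q$, then $\mathfrak a(\xi_w)=(\lambda^*\mathfrak q)^k$.
\end{itemize}

We recall the reason for (M4).
The varieties $A_i$ and $wA_i$ are $K$-isogenous, and $K$ is its own centralizer in the endomorphism algebra of the reduction.
So the relative Frobenius between their reductions lifts to a quasi-isogeny $A_i\to wA_i$. These lifts define $\xi_w$.
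For a suitable power of $w$ they are powers of the Frobenius endomorphisms $\pi_i\in K$ of models of the $A_i$,
whose ideals are given by the Shimura--Taniyama formula.

\begin{lmm}\label{lattice}
Let $v$ be a place of $\Qb$ above a prime $q$, with $\ord_v q=1$.
Each lattice $T$ defines valuations $\ord_v^T$ on the lines $M_\tau$ with the following properties.
\begin{enumerate}
\item[{\rm(i)}] They are compatible with isomorphisms, Galois conjugation, $\otimes_K$ and extension of the coefficient field.
On $M_\tau$ we have $\ord_v^{\mathfrak aT}=\ord_v^T-\ord_v\tau(\mathfrak a)$.
\item[{\rm(ii)}] For $T=H^1(A,\widehat\Z)$, the integral elements of $M_\tau$ form the projection of the de Rham cohomology of the smooth model of $A$.
\end{enumerate}
\end{lmm}

\begin{proof}
Over a large finite extension $E/\Q_q$, the module $T_q$ is a lattice in a crystalline representation.
Let $\mathfrak M(T_q)$ be its Breuil--Kisin module over $\mathfrak S=W[[u]]$ \cite{Ki}.
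Its de Rham specialization is a lattice in $M_\dR\otimes\Qb_q$.
This lattice does not depend on $E$ or on the uniformizer, and for an abelian scheme it is the integral de Rham cohomology \cite[\S4.4, \S14]{BMS}.
We define $\ord_v^T$ by its projection to $M_\tau$. Functoriality follows from \cite{Bl}.

It remains to treat $\otimes_K$.
The ring $\mathfrak S\otimes_\Z\mathcal O_K$ is regular, and $\mathfrak M(T_q)$ is free over $\mathfrak S$.
So $\mathfrak M(T_q)$ is projective, of rank one, over $\mathfrak S\otimes\mathcal O_K$. Hence
\[
\mathfrak M(T_q)\otimes_{\mathfrak S\otimes\mathcal O_K}\mathfrak M(T'_q)\longrightarrow\mathfrak M(T_q\otimes_{\mathcal O_K}T'_q)
\]
is a map of finite free Breuil--Kisin modules.
It is an isomorphism on \'etale realizations, so it is an isomorphism by full faithfulness \cite[Proposition 2.1.12]{Ki}.
\end{proof}

\section{$p$-adic heights}\label{sheight}

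Let $\log_p$ be Iwasawa's logarithm.
For $z\neq 0$ in a finite extension $E$ of $\Q_p$, we put $\Log z:=[E:\Q_p]^{-1}\log_pN_{E/\Q_p}z$. This does not depend on $E$.
For a finite place $v$ of a number field $E$ lying above $q$, and $a\in E_v^\times$, we put
\[
\ell_v(a):=\begin{cases}\Log a&(q=p),\\ -\ord_v(a)\log_pq&(q\neq p).\end{cases}
\]
For a finitely supported function $x$ on the finite places of $E$, we put
\[
\deg x:=\sum_v\frac{[E_v:\Q_q]}{[E:\Q]}\,x(v).
\]
This is unchanged when we pull $x$ back to a larger field.
For $a\in E^\times$, the function $\dv a\colon v\mapsto\ell_v(a)$ has degree $0$.

We next define the local terms above $p$.
Let $v$ be a place of $\Qb$ above $p$, given by an embedding in $\Qp$.
The group $W_p$ maps onto the decomposition group $D_v\subset G$. We write $w\mapsto\bar w$ for this map and $N$ for its kernel.
Choose bases $\nu_\tau$ of the lines $M_\tau\otimes\Qp$, and write
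\[
\Phi_w(\nu_\tau)=c_w(\tau)\,\nu_{\bar w\tau}\qquad(c_w(\tau)\in\Qp^\times).
\]

\begin{lmm}\label{local}
There are functions $P_v,u\colon G\to\Q_p$, with $u$ constant on the cosets $D_v\tau$, such that
\begin{equation}\label{cob}
\Log c_w(\tau)=P_v(\tau)-P_v(\bar w\tau)+u(\tau)\deg w\qquad(w\in W_p).
\end{equation}
The function $P_v$ is unique up to functions which are constant on these cosets.
Replacing $\nu_\tau$ by $a_\tau\nu_\tau$ adds $\Log a_\tau$ to $P_v(\tau)$.
\end{lmm}

\begin{proof}
Put $l_w(\tau):=\Log c_w(\tau)$. Then $l_{w'w}(\tau)=l_w(\tau)+l_{w'}(\bar w\tau)$.
In particular $w\mapsto l_w(\tau)$ is a homomorphism on $N$.
It vanishes on the inertia subgroup of $N$, because an open subgroup of the inertia group fixes $\nu_\tau$.
So it has the form $u(\tau)\deg w$.
The relation $w'w=(w'ww'^{-1})w'$ gives $u(\bar w'\tau)=u(\tau)$.
Therefore $l_w-u\deg w$ is a cocycle of the finite group $D_v$ with values in a $\Q_p$-vector space, and it is a coboundary.
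The other assertions are immediate.
\end{proof}

For bases defined over $\Qb$, the function $P_v$ depends only on the place $v$, since $\Log$ is Galois invariant. We put
\[
J_K:=\Big\{b\in\Z[G]\ \Big|\ \sum_{d\in D_v}b(d\tau)=0\ \text{ for all }\tau\in G\text{ and all }v\mid p\Big\}.
\]
Equivalently, $b\in J_K$ if and only if $\rho(b)=0$ for every irreducible $\rho$ with $\rho^{D_p}\neq0$.
Thus $J_K$ is a two-sided ideal which is stable under $*$. It is the annihilator of the group of ideals supported above $p$.

\begin{dfn}
Let $M$ have type $\lambda$, and let $b\in J_K$.
Choose a lattice $T$ and bases $\nu_\tau\in M_\tau$, and put
\begin{equation}\label{defx}
x(v):=\begin{cases}\sum_\tau b(\tau)P_v(\tau)&(v\mid p),\\[2pt]
-\sum_\tau b(\tau)\ord_v^T(\nu_\tau)\log_pq&(v\mid q\neq p).\end{cases}
\end{equation}
This is a finitely supported function on the finite places of a number field over which all the data are defined.
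We put $\hgt(\lambda,b):=\deg x$.
\end{dfn}

A change of bases adds a function $\dv a$ to $x$.
Replacing $T$ by $\mathfrak aT$ changes $\deg x$ by a multiple of $\sum_\tau b(\tau)=0$.
So $\hgt(\lambda,b)$ is well defined.
By (M1), (M2) and Lemma \ref{lattice}, it is bilinear and satisfies
\begin{equation}\label{inv}
\hgt(g\lambda,gb)=\hgt(\lambda,b)=\hgt(\lambda g,bg)\qquad(g\in G).
\end{equation}
We extend it $\Qp$-bilinearly.

\begin{lmm}\label{class}
There are unique numbers $\hgt(\rho)\in\Qp$, independent of $K$, such that
\begin{equation}\label{defht}
\hgt(\lambda,b)=\frac1{|G|}\sum_\rho\hgt(\rho)\Tr\rho(b\lambda^*).
\end{equation}
Here $\rho$ runs over the irreducible totally odd representations of $G$ with $\rho^{D_p}=0$.
\end{lmm}

\begin{proof}
By (\ref{inv}) we have $\hgt(\lambda y,b)=\hgt(\lambda,by^*)$ for $y\in\Qp[G]$.
Hence both sides of (\ref{defht}) vanish for $\lambda=\sum_{g}g$.
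Put $\varepsilon:=(1-c)/2$ and $\theta(y):=\hgt(\varepsilon,y)$.
If $\lambda=\varepsilon\lambda$, then $\hgt(\lambda,b)=\theta(b\lambda^*)$.
Moreover $\theta(y\varepsilon)=\theta(y)=\theta(gyg^{-1})$.
So $\theta$ is a unique linear combination of the characters of the semisimple algebra $\varepsilon J_K\otimes\Qp$. This gives (\ref{defht}).

Let $K\subset K'$. The type $\lambda'$ of $M\otimes_KK'$ is the inflation of $\lambda$.
If $b'\in J_{K'}$ has image $b$, then $\hgt(\lambda',b')=\hgt(\lambda,b)$.
Also $\rho(\lambda'^*)$ equals $[K':K]\rho(\lambda^*)$ if $\rho$ factors through $G$, and it equals $0$ otherwise.
This proves the independence of $K$.
\end{proof}

\section{A trace formula}\label{strace}

Put $K_\infty:=K\Q_\infty$ and $\mathcal G:=\Gal(K_\infty/\Q)$.
Let $\gamma_K$ be a topological generator of the central subgroup $\Gal(K_\infty/K)$ of $\mathcal G$.
Let $\widetilde K$ be the maximal abelian pro-$p$ extension of $K_\infty$ in which all finite places split completely, and put
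\[
X:=\Gal(\widetilde K/K_\infty),\qquad Y:=\Gal(\widetilde K/K),\qquad \delta:=\frac{\log_p\kappa(\gamma_K)}{[K:\Q]}.
\]
The module $X$ is a quotient of the unramified Iwasawa module $X^{\mathrm{ur}}$ of $K_\infty$. So it is finitely generated and torsion.
Let $X_0\subset X$ consist of the elements killed by $p^a(1-\gamma_K^{p^a})^a$ for some $a$.
Then $\overline X:=X/X_0$ is free of finite rank over $\Z_p$, and no eigenvalue of $\gamma_K$ on it is a $p$-power root of unity.

\begin{thm}\label{trace}
Let $\lambda,b\in J_K$. Assume that
\begin{enumerate}
\item[{\rm(a)}] $c\lambda=-\lambda$;
\item[{\rm(b)}] $b$ kills $\mathcal O_K^\times$;
\item[{\rm(c)}] $\lambda^*$ kills every class in $\mathrm{Cl}_K\otimes\Z_p$ whose image modulo the primes above $p$ lies in the image of $X_0$.
\end{enumerate}
Let $\alpha\in\Z[\mathcal G]$ be any lift of $b\lambda^*$. Then
\[
\hgt(\lambda,b)\equiv\delta\,\Tr\big(\alpha(1-\gamma_K)^{-1}\mid\overline X\otimes\Q_p\big)\mod\delta\Z_p.
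\]
\end{thm}

We first descend the function (\ref{defx}) to an unramified abelian extension of $K$, and then compute its degree by class field theory.
For a number field $E$, let $R_v$ be the $\Z_p$-span of $\ell_v(E_v^\times)$.
Let $\Div_E$ be the group of finitely supported functions $x$ on the finite places of $E$ with $x(v)\in R_v$.
Galois groups act by $(\sigma x)(v)=x(\sigma^{-1}v)$.
For an ideal $\mathfrak b$ prime to $p$, we define $[\mathfrak b]\in\Div_E$ to be $0$ above $p$, and to be $\ell_v$ of a local generator of $\mathfrak b$ at the other places.
Since $b\in J_K$, the ideal $b\mathfrak a$ is prime to $p$ for every $\mathfrak a$, and
\begin{equation}\label{princ}
[b(k)]=\dv(k^b)\qquad(k\in K^\times).
\end{equation}

Let $L$ be the subfield of the Hilbert class field of $K$ which corresponds to the kernel of $\lambda^*$ on $\mathrm{Cl}_K$. Put $H:=\Gal(L/K)$.
The primes above $p$ split completely in $L$, since $\lambda^*\in J_K$.
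Hence the modules $R_v$ are the same for $K$ and $L$, and
\begin{equation}\label{divinv}
(\Div_L)^H=\Div_K.
\end{equation}
By (a), complex conjugation acts on $H$ as $-1$. So $L\cap K_\infty=K$.

Take $M$ of type $\lambda$ as in (\ref{tensor}), with the lattice $T$ built from the $H^1(A_i,\widehat\Z)$.
Consider the $\Qb$-line $\mathcal L:=\bigotimes_\tau M_\tau^{\otimes b(\tau)}$.
Formula (\ref{defx}) attaches a function $x_\nu$ to each nonzero $\nu\in\mathcal L$, in such a way that $x_{a\nu}=x_\nu+\dv a$.
The group $\mathcal A$ acts on $\mathcal L$, and $k\in K^\times$ acts as $k^b$.
Put $\mathcal A_0:=\ker\mathfrak a$. By (M3) we have $\mathcal A_0/\mathcal O_K^\times=G_L$.
By (b) we obtain a semilinear action of $G_L$ on $\mathcal L$. It is continuous, because the $A_i$ are defined over a number field.
So the invariants of $\mathcal A_0$ form an $L$-line $\mathcal L_L$. The abelian group $\mathcal A/\mathcal A_0$ acts on it.

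\begin{lmm}\label{descent}
Let $0\neq\nu\in\mathcal L_L$. Then $x_\nu\in\Div_L$.
If $\xi\in\mathcal A$ lies over $\sigma$ and $\xi\nu=a\nu$, then
\begin{equation}\label{rec}
(\sigma-1)x_\nu=\dv a-[b\,\mathfrak a(\xi)].
\end{equation}
\end{lmm}

\begin{proof}
For $v\mid p$, functoriality gives $x_{\xi\nu}(\sigma v)=x_\nu(v)$.
For $v\nmid p$ it gives $\ord^{\xi T}_{\sigma v}(\xi\nu)=\ord^T_v(\nu)$, where $\xi T=\mathfrak a(\xi)T$.
Together with Lemma \ref{lattice}-(i), this proves (\ref{rec}) as an identity of functions on the places of $\Qb$.
Taking $\xi\in\mathcal A_0$, we see that $x_\nu(v)$ depends only on $v|_L$.
It remains to show that $x_\nu(v)\in R_v$.

Let $v\nmid p$, and let $I$ be the inertia group of $K_v$.
For $w\in I$, the lifts $A_i\to wA_i$ in (M4) reduce to the identity.
They form a descent datum to $K_v^{\mathrm{ur}}$, and the resulting model has unramified torsion points of order prime to $v$.
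So this model has good reduction \cite{ST}.
By Lemma \ref{lattice}, the line $\mathcal L\otimes\Qb_q$ has a basis of valuation $0$ which is fixed by all $\xi_w$, $w\in I$.
These $\xi_w$ lie in $\mathcal A_0$, so they also fix $\nu$.
Hence the ratio of the two vectors lies in $K_v^{\mathrm{ur}}$, and $x_\nu(v)\in R_v$.

Let $v\mid p$. By (M4) and $\lambda^*\in J_K$, we have $\xi_w\in\mathcal A_0$ for all $w\in N$.
Choose models of the $A_i$ with good reduction over one finite extension of $K_v$, and put $\pi:=\prod\pi_i^{n_i}$.
Then $\pi$ is a unit, and $\pi\bar\pi=1$ by (a). So $\pi$ is a root of unity.
Therefore an open subgroup of finite index in $N$ fixes a basis of each line $M_\tau\otimes\Qp$.
By Hilbert's Theorem 90, these lines have bases $\nu_\tau$ fixed by $N$.
Since $N$ is normal in $W_p$, we get $c_w(\tau)\in K_v^\times$ for all $w\in W_p$. Also $u=0$ in (\ref{cob}).
So $P_v(\tau)-P_v(d\tau)\in R_v$ for $d\in D_v$.
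As $b\in J_K$, it follows that $\sum_\tau b(\tau)P_v(\tau)\in R_v$.
Finally, $\nu$ and $\bigotimes\nu_\tau^{b(\tau)}$ are both fixed by $N$, so their ratio lies in $K_v^\times$.
\end{proof}

Let $E$ be a finite extension of $K$ inside $\widetilde K$.
The local reciprocity maps satisfy
\[
\log_p\kappa(\mathrm{rec}_v(a))=-[E_v:\Q_q]\,\ell_v(a)
\]
at all finite places $v$, and $\log_p\kappa$ is injective on every decomposition group in $\Gal(\widetilde K/E)$.
Therefore the Artin map induces a $\Z_p$-linear map
\begin{equation}\label{art}
r_E\colon\Div_E\to\Gal(\widetilde K/E)^{\mathrm{ab}},\qquad \log_p\kappa(r_E(x))=-[E:\Q]\deg x.
\end{equation}
It kills $\dv E^\times$, it is Galois equivariant, and it carries the inclusion $\Div_K\subset\Div_E$ to the transfer.
In particular $\deg\Div_K\subset\delta\Z_p$.

\begin{proof}[Proof of Theorem \ref{trace}]
\emph{Step 1: a basis of $\overline X$.}
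By (\ref{princ}), the element $r_K[b\,\mathfrak a(\xi)]\in Y^{\mathrm{ab}}$ depends only on the image $\sigma$ of $\xi$ in $G_K$.
It defines a homomorphism $h$ on $G_K$ which factors through the $p$-part $H_p$ of $H$. We have
\begin{equation}\label{h}
h(\sigma)=\alpha\cdot\sigma\quad\text{in }Y^{\mathrm{ab}}.
\end{equation}
Indeed, this holds for Frobenius elements away from $p$ by (M3), and both sides are continuous.

The map $X\to H_p$ is surjective because $L\cap K_\infty=K$, and it factors through $\overline X$ by (c).
Choose $z_1,\dots,z_r\in X$ which give a basis of $\overline X$ such that the kernel of $\overline X\to H_p$ is $\bigoplus d_i\Z_pz_i$, where each $d_i$ is a power of $p$.
Let $s_i\in H_p$ be the image of $z_i$.
Choose further elements $s_i$ ($i>r$), of orders $d_i$ prime to $p$, so that $H=\prod_i\langle s_i\rangle$.
Let $L_i$ be the fixed field of $\prod_{j\neq i}\langle s_j\rangle$.

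\emph{Step 2: reduction to cyclic extensions.}
Choose $\xi_i\in\mathcal A$ over $s_i$ and put $\mathfrak b_i:=b\,\mathfrak a(\xi_i)$.
Then $\mathfrak a(\xi_i)^{d_i}=(\beta_i)$ for some $\beta_i\in K^\times$, and $\xi_i^{d_i}$ acts on $\mathcal L_L$ as $\beta_i^b$.
The ideal $(\beta_i^b)$ is a $d_i$th power, and $L_i/K$ is cyclic and unramified.
By the Hasse norm theorem, $\beta_i^b=N_{L_i/K}a_i$ for some $a_i\in L_i^\times$.

The semilinear operators $a_i^{-1}\xi_i$ on $\mathcal L_L$ commute with each other, and $(a_i^{-1}\xi_i)^{d_i}=1$.
So they define a semilinear action of $H$.
By Hilbert's Theorem 90, there is a nonzero $\nu\in\mathcal L_L$ with $\xi_i\nu=a_i\nu$ for all $i$.
By Lemma \ref{descent}, the element
\[
(s_i-1)x_\nu=\dv a_i-[\mathfrak b_i]
\]
lies in $\Div_{L_i}$, and its norm to $K$ is zero.
Since $\Div_{L_i}$ is a sum of permutation modules over $\Z_p$, its $H^1$ vanishes. So there is $x_i\in\Div_{L_i}$ with
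\begin{equation}\label{cyc}
(s_i-1)x_i=\dv a_i-[\mathfrak b_i].
\end{equation}
Then $x_\nu-\sum_ix_i$ is fixed by $H$, so it lies in $\Div_K$ by (\ref{divinv}).
Moreover $d_i\deg x_i$ is the degree of the norm of $x_i$, so $\deg x_i\in\delta\Z_p$ for $i>r$. Hence
\begin{equation}\label{sum}
\hgt(\lambda,b)=\deg x_\nu\equiv\sum_{i\le r}\deg x_i\mod\delta\Z_p.
\end{equation}

\emph{Step 3: the cyclic case.}
Let $i\le r$. Then $L_i\subset\widetilde K$.
Put $Y_i:=\Gal(\widetilde K/L_i)$ and $X_i:=X\cap Y_i$, and lift $\gamma_K$ to $\tilde\gamma\in Y_i$. Then
\[
Y_i^{\mathrm{ab}}=X_i/(1-\gamma_K)X_i\ \oplus\ \Z_p\tilde\gamma .
\]
Let $j\in\Z_p$ be the coefficient of $\tilde\gamma$ in $r_{L_i}(x_i)$. By (\ref{art}) we have
\[
\deg x_i=-\delta j/d_i .
\]
The element $s_i$ acts on $Y_i^{\mathrm{ab}}$ as conjugation by $z_i$.
It fixes the first summand, since $X$ is abelian, and it sends $\tilde\gamma$ to $\tilde\gamma+(1-\gamma_K)z_i$.
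Since $X$ maps onto $Y/Y_i$, the transfer from $Y$ to $Y_i$ is multiplication by $d_i$ on $X$.
We have $r_K[\mathfrak b_i]=\alpha z_i$ by (\ref{h}).
Applying $r_{L_i}$ to (\ref{cyc}), we obtain
\[
j(1-\gamma_K)z_i+d_i\alpha z_i\in(1-\gamma_K)X_i.
\]
Let $B$ be the matrix of $\alpha(1-\gamma_K)^{-1}$ in the basis $z_1,\dots,z_r$ of $\overline X\otimes\Q_p$.
Then $jz_i+d_iBz_i$ lies in the image of $X_i$. So its $i$th coordinate $j+d_iB_{ii}$ lies in $d_i\Z_p$.
Therefore $\deg x_i\equiv\delta B_{ii}\bmod\delta\Z_p$. (The argument includes the case $d_i=1$.)
We sum over $i$ and use (\ref{sum}).
\end{proof}

\section{Interpolation of heights and $p$-adic $L$-functions}\label{smain}

Fix a topological generator $\gamma$ of $\Gamma$.
The ring $\Lambda$ is a principal ideal domain. Its maximal ideals correspond to the characters $\phi$ of $\Gamma$, and a nonzero element has finitely many zeros.
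For $F\in\mathrm{Frac}\,\Lambda$ we put
\[
\partial F(\phi):=\tfrac{d}{ds}F(\phi\langle\kappa\rangle^s)\big|_{s=0}.
\]
This derivation preserves $\Lambda$.

Let $\rho$ be an irreducible totally odd Artin representation. It factors through some $K$ as above.
Put $\mathcal G_0:=\Gal(K_\infty/\Q_\infty)$, which is a finite group. Following Greenberg \cite{Gr}, we put
\[
f_\rho(\phi):=\det\big(\phi(\gamma)-\gamma\mid(X^{\mathrm{ur}}\otimes_{\Z_p}\rho^\vee)^{\mathcal G_0}\big).
\]
The order of $f_\rho$ at $\phi$ is the multiplicity of $\rho\phi$ in a composition series of $X^{\mathrm{ur}}\otimes\Qp$.

We shall use the fact that every constituent of $\ker(X^{\mathrm{ur}}\to\overline X)\otimes\Qp$ occurs in the permutation representation $\Pi$ on the finitely many places of $K_\infty$ above $p$.
Such a constituent has nonzero $D_p$-invariants.
For the kernel of $X^{\mathrm{ur}}\to X$ this is clear, since it is generated by Frobenius elements above $p$.
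A constituent of $X_0\otimes\Qp$ occurs in the coinvariants of $X\otimes\Qp$ under some $\gamma_K^{p^a}$,
hence in $\Gal(\widetilde K/K')^{\mathrm{ab}}\otimes\Qp$ for a finite layer $K'$ of $K_\infty/K$.
By the finiteness of the class number, this space is spanned by the inertia groups above $p$. These inject into $\Gamma$, so the space is a quotient of $\Pi$.

For a central element $e\in\Z[\mathcal G]$, let $e(\phi)$ be the scalar by which it acts on $\rho\phi$. The function $\phi\mapsto e(\phi)$ belongs to $\Lambda$.

\begin{lmm}\label{elt}
Let $\phi_0$ be non-exceptional. There is a central element $e\in(1-c)\Z[\mathcal G]$ with $e(\phi_0)\neq0$ which kills $\Pi$, $X_0$ and the units of $K_\infty$.
\end{lmm}

\begin{proof}
Put $\pi:=\rho\phi_0$.
Take a power $\gamma_1=\gamma_K^{p^a}$ which acts trivially on $\Pi$, and let $G_1$ be the finite quotient of $\mathcal G$ by the closed subgroup it generates.
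If $\pi(\gamma_1)\neq1$, put $e_1:=1-\gamma_1$.
Otherwise $\pi$ is a representation of $G_1$ which does not occur in $\Pi$.
The sum of the central idempotents of all such representations lies in $\Q[G_1]$.
We clear its denominators and lift it to a central element $e_1\in\Z[\mathcal G]$.
This is possible because each conjugacy class of $\mathcal G\subset G_1\times\Gamma$ maps bijectively onto one of $G_1$.
In both cases $e_1$ kills $\Pi$ and $\pi(e_1)\neq0$.
By the fact above, $(pe_1)^k$ kills $X_0$ for large $k$.

Since $\pi\not\cong\kappa$, the set of $g\in\mathcal G$ with $\Tr\pi(g)\neq\kappa(g)\dim\pi$ is open and non-empty whenever $\mu_p\subset K_\infty$.
In that case, choose such a $g$ with $\kappa(g)\in\Z$, and put $e_2:=\sum_{g'}(g'-\kappa(g))$, where $g'$ runs over the conjugates of $g$.
Then $e_2$ kills $\mu_{p^\infty}$ and $\pi(e_2)\neq0$. If $\mu_p\not\subset K_\infty$, put $e_2:=1$.

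Let $t$ be the number of roots of unity of order prime to $p$ in $K_\infty$.
Since $1-c$ maps units to roots of unity, $e:=t(1-c)(pe_1)^ke_2$ has the required properties.
\end{proof}

\begin{thm}\label{interp}
There is a unique $\mathcal H_\rho\in\mathrm{Frac}\,\Lambda$ such that $\mathcal H_\rho(\psi)=\hgt(\rho\psi)$ for all non-exceptional $\psi$ of finite order.
The function $\mathcal H_\rho-\partial f_\rho/f_\rho$ has no pole at any non-exceptional point.
\end{thm}

\begin{proof}
Let $\phi_0$ be non-exceptional and take $e$ as in Lemma \ref{elt}.
Let $\Q_n$ be the $n$th layer of $\Q_\infty$, and put $K_n:=K\Q_n$, $G_n:=\Gal(K_n/\Q)$.
We take $n$ so large that $K_n\cap\Q_\infty=\Q_n$. Then $|G_n|=p^n|\mathcal G_0|$.
Let $\gamma_n$ be the generator of $\Gal(K_\infty/K_n)$ which maps to $\gamma^{p^n}$.
The module $\overline X$ and the number
\[
\delta=\frac{\log_p\kappa(\gamma_n)}{[K_n:\Q]}=\frac{\log_p\langle\kappa\rangle(\gamma)}{|\mathcal G_0|}
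\]
do not depend on $n$. Put $V:=\overline X\otimes\Qp$.

Let $g\in G_n$. Let $\tilde g\in\mathcal G$ be its unique lift whose image in $\Gamma$ is $\gamma^j$ with $0\le j<p^n$.
We apply Theorem \ref{trace} to $K_n$, with $\lambda^*=e^2$, $b=ge$ and $\alpha=\tilde ge^3$.
Conditions (a) and (b) are clear.
Condition (c) holds because the first factor $e$ moves the classes in question into the span of the primes above $p$, and the second kills this span.
By (\ref{defht}) we get
\begin{equation}\label{fourier}
\frac1{|G_n|}\sum_{\rho'}\hgt(\rho')\Tr\rho'(ge^3)=\delta\Tr\big(\tilde ge^3(1-\gamma_n)^{-1}\mid V\big)+\delta z_n(g)
\end{equation}
with $z_n(g)\in\Z_p$.

Let $\psi$ be a character of $\Gal(\Q_n/\Q)$.
We multiply (\ref{fourier}) by $\Tr(\rho\psi)(g^{-1})$ and sum over $g\in G_n$.
The left side becomes $e(\psi)^3\hgt(\rho\psi)$, which we read as $0$ if $\psi$ is exceptional.
In the first term on the right, the sum over the $g$ with a given $j$ produces $|\mathcal G_0|$ times the projector onto $U:=(V\otimes\rho^\vee)^{\mathcal G_0}$.
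The sum over $j$ is then computed by the identity
\[
\sum_{j=0}^{p^n-1}\big(\psi(\gamma)^{-1}\gamma\big)^j\,(1-\gamma^{p^n})^{-1}=\big(1-\psi(\gamma)^{-1}\gamma\big)^{-1}\quad\text{on }U.
\]
Let $\phi_1,\dots,\phi_d$ be the characters of $\Gamma$ in a composition series of $U$. None of them has finite order.
The element $e$ acts on $U$ through $V$, and on the generalized $\phi_i$-eigenspace its only eigenvalue is $e(\phi_i)$.
We obtain
\begin{equation}\label{remainder}
\begin{split}
e(\psi)^3\hgt(\rho\psi)&-\log_p\langle\kappa\rangle(\gamma)\sum_{i=1}^d\frac{e(\phi_i)^3\,\psi(\gamma)}{\psi(\gamma)-\phi_i(\gamma)}\\
&=\delta\sum_{g\in G_n}z_n(g)\Tr\rho(g^{-1})\,\psi(g)^{-1}.
\end{split}
\end{equation}
Let $\mathcal O$ be the ring generated over $\Z_p$ by the values of $\Tr\rho$.
The right side of (\ref{remainder}) is the value at $\psi$ of an element of $\delta\mathcal O[\Gal(\Q_n/\Q)]$.
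The left side does not depend on $n$.
So these elements form a projective system, and they define an element of $\delta\mathcal O[[\Gamma]]\subset\Lambda$.

Put $\bar f(\phi):=\prod_i(\phi(\gamma)-\phi_i(\gamma))$.
Each function $(e(\phi)^3-e(\phi_i)^3)/(\phi(\gamma)-\phi_i(\gamma))$ belongs to $\Lambda$.
Hence there is $R\in\Lambda$ with
\[
\hgt(\rho\psi)=\frac{\partial\bar f}{\bar f}(\psi)+\frac{R(\psi)}{e(\psi)^3}
\]
for all $\psi$ of finite order with $e(\psi)\neq0$.
Let $\mathcal H_\rho$ be the function on the right.
An element of $\mathrm{Frac}\,\Lambda$ is determined by infinitely many of its values, so $\mathcal H_\rho$ does not depend on $\phi_0$ or $e$.
The function $R/e^3$ is regular at $\phi_0$. The functions $\bar f$ and $f_\rho$ have the same order at $\phi_0$, by the fact stated before Lemma \ref{elt}.
So $\mathcal H_\rho-\partial f_\rho/f_\rho$ is regular at $\phi_0$.
If $\phi_0$ has finite order, we also get $\mathcal H_\rho(\phi_0)=\hgt(\rho\phi_0)$.
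\end{proof}

We now bring in the $L$-functions.
The $p$-adic Artin $L$-functions are obtained from those of Deligne and Ribet by Brauer induction \cite{Gr}.
There is a nonzero $\mathcal L_\rho\in\mathrm{Frac}\,\Lambda$ with
\[
\mathcal L_\rho(\psi\langle\kappa\rangle^s)=L_p(s,(\rho\psi)^\vee\omega)
\]
for all $\psi$ of finite order.
Wiles' theorem \cite[Theorems 1.2, 1.3]{Wi}, in the form for Artin representations due to Greenberg \cite{Gr}, implies that
\begin{center}
{\rm(MC)}\quad $\mathcal L_\rho$ and $f_\rho$ have the same order at every non-exceptional point.
\end{center}

\begin{thm}\label{main}
Let $p$ be odd and let $\rho$ be an irreducible totally odd Artin representation.
There is $E_\rho\in\mathrm{Frac}\,\Lambda$, with no pole at any non-exceptional point, such that
\[
\hgt(\rho\psi)=\frac{L_p'(0,(\rho\psi)^\vee\omega)}{L_p(0,(\rho\psi)^\vee\omega)}+E_\rho(\psi)
\]
for all non-exceptional $\psi$ of finite order.
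For every non-exceptional $\phi$, the residue of $s\mapsto\mathcal H_\rho(\phi\langle\kappa\rangle^s)$ at $s=0$ is the order of vanishing of $\mathcal L_\rho$ at $\phi$.
\end{thm}

\begin{proof}
Put $E_\rho:=\mathcal H_\rho-\partial\mathcal L_\rho/\mathcal L_\rho$.
By (MC), the function $\partial\mathcal L_\rho/\mathcal L_\rho-\partial f_\rho/f_\rho$ is regular at every non-exceptional point.
Both assertions now follow from Theorem \ref{interp}.
\end{proof}

\begin{crl}\label{cons}
Assume that $\rho$ has no exceptional point.
\begin{enumerate}
\item[{\rm(i)}] There is a constant $C$ such that, for all $n$,
\[
\sum_{\psi^{p^n}=1}\hgt(\rho\psi)\equiv\sum_{\psi^{p^n}=1}\frac{L_p'(0,(\rho\psi)^\vee\omega)}{L_p(0,(\rho\psi)^\vee\omega)}\mod p^{n-C}.
\]
That is, Conjecture \ref{conj} holds modulo $p^{n-C}$ after base change to $\Q_n$.
\item[{\rm(ii)}] If Conjecture \ref{conj} holds for infinitely many twists $\rho\psi$, then it holds for all of them.
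\item[{\rm(iii)}] Conjecture \ref{conj} for infinitely many twists $\rho\psi$ implies {\rm(MC)} for $\rho$, without the use of \cite{Wi}.
\end{enumerate}
\end{crl}

\begin{proof}
We have $E_\rho\in\Lambda$, so $E_\rho$ is a bounded measure on $\Gamma$.
The sum $\sum_{\psi^{p^n}=1}E_\rho(\psi)$ is $p^n$ times the measure of $\Gamma^{p^n}$. This gives (i).
A nonzero element of $\Lambda$ has finitely many zeros, which gives (ii).
Under the hypothesis of (iii) we have $\mathcal H_\rho=\partial\mathcal L_\rho/\mathcal L_\rho$.
By Theorem \ref{interp}, the logarithmic derivative of $\mathcal L_\rho/f_\rho$ then has no pole. So $\mathcal L_\rho/f_\rho$ has neither zeros nor poles.
\end{proof}

\section{Fermat curves and the main conjecture}\label{sfermat}

In this section we do not assume (MC).
Let $m>1$ be a power of $p$, and let $K:=\Q(\mu_m)$.
We write $\tau_t\in G$ for the element which corresponds to $t\in(\Z/m\Z)^\times$, and $\langle\,\cdot\,\rangle$ for the fractional part. We take $0<t<m$.
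On the Fermat curve $F_m\colon x^m+y^m=1$, consider the classes
\[
\eta_t:=x^{t-1}y^{t-m}dx .
\]
They span the de Rham realization of a summand $M$ of $H^1(F_m)$, which is cut out by an idempotent of $\Z[\frac1p][\mu_m\times\mu_m]$.
The action of the first factor $\mu_m$ makes $M$ a $K$-motive, with $\eta_t\in M_{\tau_t}$.
Since $\eta_t$ is holomorphic exactly when $2t<m$, the type of $M$ is
\[
\lambda(\tau_t)=1-2\langle\tfrac tm\rangle+\langle\tfrac{2t}m\rangle .
\]

The curve $F_m$ is smooth over $\Z[\frac1p]$.
For $2t<m$, the form $\eta_t$ generates its eigenspace in the de Rham cohomology over $\Z[\frac1p]$.
The cup product of $\eta_t$ and $\eta_{m-t}$ is $(m-2t)^{-1}$ times a unit of $\Z[\frac1p]$ \cite[proof of Lemma 5]{Ka1}.
By Poincar\'e duality, the classes
\[
\nu_t:=\begin{cases}\eta_t&(2t<m),\\ \langle\frac{2t}m\rangle\eta_t&(2t>m)\end{cases}
\]
generate their eigenspaces over $\Z[\frac1p]$.
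With these bases and the lattice given by the cohomology of $F_m$, the function (\ref{defx}) vanishes away from $p$.

Let $\Gamma_p$ be the function on $\Q_p-\Z_p$ defined in \cite[\S4]{Ka1}.
By its construction, $\log_p\Gamma_p$ is Diamond's log gamma function.
It has values in $\Q_p$ and satisfies $\log_p\Gamma_p(z+1)=\log_pz+\log_p\Gamma_p(z)$.
Put $B_t:=\Gamma_p(\frac tm)^2/\Gamma_p(\frac{2t}m)$.
Coleman's formula, in Kashio's form \cite[Theorem 1-(ii)]{Ka1}, states that
\[
\Phi_w(\eta_t)=\zeta\,p^{\frac12}\,\frac{B_t}{B_{t'}}\,\eta_{t'}\qquad(\deg w=1,\ t'\equiv\kappa(w)t\bmod m)
\]
with a root of unity $\zeta$ depending on $w$ and $t$.
The elements of degree $1$ generate $W_p$, and the classes $\nu_t$ are defined over $\Q$.
So at every place $v\mid p$, equation (\ref{cob}) holds for the bases $\nu_t$ with $u=0$ and
\[
P_v(\tau_t)=2\log_p\Gamma_p(\langle\tfrac tm\rangle)-\log_p\Gamma_p(\langle\tfrac{2t}m\rangle).
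\]

Let $\chi$ be an odd character of $G$, and put $b:=\sum_t\chi(t)^{-1}\tau_t\in J_K\otimes\Qp$.
Since $\log_pm=0$, we have the well-known formulas \cite{FG}
\[
L_p(0,\chi^{-1}\omega)=-\sum_t\chi(t)^{-1}\tfrac tm,\qquad
L_p'(0,\chi^{-1}\omega)=\sum_t\chi(t)^{-1}\log_p\Gamma_p(\tfrac tm).
\]
They give
\[
\hgt(\lambda,b)=(2-\chi(2))\,L_p'(0,\chi^{-1}\omega),\qquad \chi(\lambda^*)=(2-\chi(2))\,L_p(0,\chi^{-1}\omega).
\]
On the other hand, (\ref{defht}) reads $\hgt(\lambda,b)=\chi(\lambda^*)\hgt(\chi)$.
As $\chi(2)\neq2$, Conjecture \ref{conj} holds for every odd Dirichlet character $\chi$ of $p$-power conductor.

If $i$ is odd and $i\not\equiv1\bmod p-1$, then $\omega^i$ has no exceptional point.
So Corollary \ref{cons}-(iii) applies, and we recover the following theorem.

\begin{crl}[Mazur--Wiles]\label{mw}
Let $i$ be odd with $i\not\equiv1\bmod p-1$.
Then the characteristic polynomial $f_{\omega^i}$ of the $\omega^i$-part of the unramified Iwasawa module of $\Q(\mu_{p^\infty})$
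and the Iwasawa series $\mathcal L_{\omega^i}$ of $L_p(s,\omega^{1-i})$ have the same zeros, with the same multiplicities.
\end{crl}

Both $\mu$-invariants vanish by \cite{FW}. Hence this is the full main conjecture for $\Q(\mu_{p^\infty})$.

\end{document}
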